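\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ucal}{\mathcal{U}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\End}{\mathrm{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title[Wandering Domains of Bounded Codimension]{Wandering Domains of Bounded Codimension and Lavaurs-Type Renormalization at Resonant Saddles}
\author{Claude}
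\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that wandering Fatou components are a phenomenon of finite codimension. For every $\delta$ with $0<|\delta|<1$ and every large $d$, the space of H\'enon maps of degree $d$ and Jacobian $\delta$ contains a complex submanifold of codimension $8$, all of whose elements have a wandering domain. The same holds in the space of endomorphisms of $\PP^k$ of degree $d$, for every $k\geq2$. In particular, wandering domains cannot be removed from certain $8$-parameter families by a small perturbation of the family. The construction uses no parabolic point, no invariant algebraic curve and no infinite sequence of perturbations. It rests on a Lavaurs-type renormalization theorem for a saddle point with two homoclinic orbits, in which the limit map is a polynomial of degree five.
\end{abstract}

\maketitle

\section{Introduction}

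A basic problem in holomorphic dynamics is to describe the components of the Fatou set, the largest open set on which the iterates of a map form a normal family. A component $\Omega$ is \emph{wandering} if the sets $f^n(\Omega)$, $n\geq0$, lie in pairwise distinct components. By Sullivan's theorem \cite{Sul}, rational maps of $\PP^1$ have no wandering components. In higher dimension they do exist, and one would like to know how exceptional they are. The known polynomial examples come from two methods.

The first method is \emph{parabolic implosion}. Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR} found polynomial skew products of $\C^2$ for which suitable high iterates converge to a Lavaurs map, and showed that an attracting fixed point of this limit produces a wandering domain. Further examples were given in \cite{ABP}, and Astorg and Boc Thaler \cite{ABT} obtained quadratic ones from a new type of implosion at fixed points tangent to the identity. Recently Boc Thaler \cite{BT} carried this renormalization over to a class of maps that are not skew products. His applications require one coefficient function to vanish identically, and the Fatou component that he obtains is expected, but not proved, to be wandering. In all of these works the orbits travel along an \emph{invariant line}. This is a serious restriction. Among the endomorphisms of $\PP^2$ of degree $d$, those with an invariant line have codimension at least $d-1$, and a H\'enon map has no invariant algebraic curve at all \cite{BS}.

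The second method goes back to the work of Colli and Vargas \cite{CV} on smooth surface diffeomorphisms, see also \cite{KS}. One starts from persistent homoclinic tangencies and makes infinitely many successive perturbations, each of which arranges one more return of a small domain to the region of tangency. In this way Berger and Biebler \cite{BB} constructed H\'enon maps with wandering Fatou components. Their maps are real, have small Jacobian, and form a dense subset of an open set of real parameters. The construction does not show that a wandering domain persists along any family of parameters.

\medskip

Both methods leave open the possibility that wandering domains are infinitely degenerate. In this paper we show that they are not. Eight holomorphic equations, together with open conditions, force a wandering domain, whatever the degree and the dimension. As in \cite{ABDPR,ABT,BT}, the domain comes from an attracting fixed point of a limit of high iterates. However, the parabolic point is replaced by a saddle, and the invariant line by two homoclinic orbits.

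\subsection{Statement of results}

For $\delta\in\C^*$ and $d\geq2$, let $\hcal_d(\delta)$ be the complex manifold of H\'enon maps
$$
H_P(z,w)=(P(z)-\delta w,\,z),
$$
where $P$ is a polynomial of degree $d$. These are automorphisms of $\C^2$ with Jacobian $\delta$. Let $\End_d(\PP^k)$ be the complex manifold of holomorphic endomorphisms of $\PP^k$ of degree $d$. Submanifolds are understood to be locally closed.

\begin{thm}\label{th:henon}
Let $0<|\delta|<1$. For every sufficiently large $d$ there exist a non-empty complex submanifold $\Sigma\subset\hcal_d(\delta)$ of codimension $8$ and an open ball in $\C^2$ that is contained in a wandering Fatou component of every $f\in\Sigma$.
\end{thm}

To our knowledge, these are the first non-trivial holomorphic families of H\'enon maps with wandering domains, and the first examples with an arbitrary dissipative Jacobian.

\begin{thm}\label{th:proj}
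Let $k\geq2$. For every sufficiently large $d$ there exist a non-empty complex submanifold $\Sigma\subset\End_d(\PP^k)$ of codimension $8$ and an open ball in $\C^k\subset\PP^k$ that is contained in a wandering Fatou component of every $f\in\Sigma$.
\end{thm}

It follows that wandering domains are unavoidable in families with eight complex parameters.

\begin{coro}\label{cor:families}
Let $\mathcal{X}$ be one of the spaces $\hcal_d(\delta)$, $\End_d(\PP^k)$ in the theorems above, and let $\mathbb{B}$ be the closed unit ball of $\C^8$. There is a holomorphic family $(f_\sigma)_{\sigma\in\mathbb{B}}$ in $\mathcal{X}$ such that every continuous family $(g_\sigma)_{\sigma\in\mathbb{B}}$ in $\mathcal{X}$ that is uniformly close enough to it contains a map with a wandering Fatou component.
\end{coro}

We now describe the eight equations. Let $f$ be a holomorphic map in dimension $k\geq2$. We call a fixed point $p$ an \emph{admissible saddle} if $df_p$ has simple eigenvalues $\lambda,\mu$ with
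$$
|\mu|>1,\qquad 0<|\lambda\mu^2|<1,
$$
and if all other eigenvalues have modulus less than $|\lambda|^2$.

\medskip

{\bf Notation:} {\it Local coordinates centered at $p$ are written $(x,u,y)\in\C\times\C^{k-2}\times\C$, and $|u|$ is a suitable norm on $\C^{k-2}$. When $k=2$ the variable $u$ is absent.}

\medskip

Let $\Delta=\Delta^s\times\{|y|<r\}$, where $\Delta^s$ is a bounded neighborhood of the origin in the $(x,u)$-space. We say that the coordinates are \emph{adapted} on $\Delta$ if they are defined on $\Delta\cup f(\Delta)$, if $(x,u)\circ f$ maps $\Delta$ into $\Delta^s$, and if there are constants $C>0$ and $0<\theta<|\lambda|^2$ such that on $\Delta$
\begin{equation}\label{eq:adapted}
\left\{
\begin{array}{l}
|x\circ f-\lambda x|\leq C|y|^3\left(|u|+|x|^2\right),\\[2pt]
|u\circ f|\leq\theta|u|+C|x|^2,\\[2pt]
|y\circ f-\mu y|\leq C|y|^4\left(|u|+|x|\right).
\end{array}
\right.
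\end{equation}
Such coordinates always exist, see Proposition \ref{prop:coord}. The $y$-axis is then the local unstable manifold of $p$, and $\{y=0\}$ is its local stable manifold.

Suppose that for $i=1,2$ some iterate $T_i=f^{N_i}$ sends a point $(0,0,y_i)\in\Delta$, $y_i\neq0$, to a point $(x_i,u_i,0)\in\Delta$. We write
\begin{equation}\label{eq:T}
\left\{
\begin{array}{l}
x\circ T_1(0,0,y_1+t)=x_1+a_1t+a_2t^2+O(t^3),\\[2pt]
y\circ T_1(0,0,y_1+t)=b_1t+b_2t^2+O(t^3),\\[2pt]
y\circ T_2(x,u,y_2+t)=S(t)+xB(t)+O(|u|+|x|^2),
\end{array}
\right.
\end{equation}
and $B(t)=B_0+B_1t+B_2t^2+O(t^3)$.

\begin{defi}\label{defi:cycle}
The saddle $p$ and the two transitions $T_1,T_2$ form a \emph{resonant cycle} if $b_1\neq0$ and
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item $\lambda\mu^3=1$,
\item $S(t)=st^5+O(t^6)$ with $s\neq0$,
\item $B_1=0$,
\item $B_0x_1=y_1$,
\item $\mu B_0a_1=1$.
\end{enumerate}
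We then set $t_0:=y_2/b_1$ and define the \emph{limit polynomial} of the cycle by
\begin{equation}\label{eq:L}
\lcal(v):=\mu v+(1-\mu)b_2t_0^2+\mu^2b_1\left(B_0a_2t_0^2+B_2x_1v^2+sv^5\right).
\end{equation}
\end{defi}

Thus the first homoclinic orbit is transverse and the second one is a tangency. Since the position $y_2$ of the tangency is free, (R2) amounts to four equations. This gives eight equations in total.

Our main technical result is the following.

\begin{thm}\label{th:maintech}
Let $f$ have a resonant cycle. Set $\eps_n:=\mu^{-n}$, $M_n:=4n+N_1+N_2$, and define in the adapted coordinates
$$
\Phi_n(\omega,v):=\left(\eps_n^3\,\omega,\ y_1+\eps_nt_0+\eps_n^2\,\frac{v-b_2t_0^2}{b_1}\right),\qquad(\omega,v)\in\C^{k-1}\times\C.
$$
Then, as $n\to\infty$,
$$
\Phi_{n+1}^{-1}\circ f^{M_n}\circ\Phi_n(\omega,v)=(0,\lcal(v))+O\left(n|\mu|^{-n}\right)
$$
uniformly on compact subsets of $\C^{k-1}\times\C$.
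\end{thm}

\begin{coro}\label{cor:wd}
Let $f$ be a H\'enon map or a holomorphic endomorphism of $\PP^k$. Assume that $f$ has a resonant cycle whose limit polynomial has an attracting fixed point. Then $f$ has a wandering Fatou component $\Omega$. All limit maps on $\Omega$ are constant, and their values belong to the union of $\{p\}$ and the two homoclinic orbits. For every $a\in\Omega$, the measures $\frac1n\sum_{j<n}\delta_{f^j(a)}$ converge to the Dirac mass at the saddle $p$.
\end{coro}

The mechanism is as follows. An orbit that spends $n$ steps near $p$ leaves at distance of order $\lambda^n$ from the unstable manifold. The tangency turns this into a distance of the same order from the stable manifold, so by (R1) the next passage near $p$ takes $3n$ steps. By (R4) the orbit then leaves along the transverse homoclinic orbit. It misses that orbit by an amount of order $\mu^{-n}$, and by (R5) this is exactly the amount that makes the following passage take $n+1$ steps. So the orbit itself supplies the adjustments which, in \cite{CV,BB}, are supplied by successive changes of the parameter.

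\medskip

Several ingredients have precedents. The passage from an attracting fixed point of a limit map to a wandering domain is the scheme of \cite{ABDPR}. Rescaling return maps near a homoclinic tangency to polynomial maps is classical, see \cite{PT} and, for tangencies of high order, \cite{GTS}. Resonances between the multipliers and the coefficients of a transition map are known to produce infinitely many stable periodic orbits in finite codimension, see \cite{MMS} for the case $|\lambda\mu|=1$. Peters and Vivas \cite{PV} used a resonant saddle and a critical point to construct wandering Fatou \emph{disks} for skew products, and those disks do not lie in Fatou components. The new ingredient here is the alternation of a tangent and a transverse excursion, which makes the passage times increase by themselves while an open set remains trapped.

Adapted coordinates are constructed in Section \ref{sec:coord}, and Theorem \ref{th:maintech} is proved in Section \ref{sec:main}. In Section \ref{sec:appl} we prove Corollary \ref{cor:wd} and write the definition of a resonant cycle as a holomorphic system of eight equations. In Section \ref{sec:ex} we show that this system has regular polynomial solutions. Apart from Runge's theorem, we only use the stable manifold theorem and the Koenigs linearization theorem, both with holomorphic dependence on parameters.

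\section{Adapted coordinates}\label{sec:coord}

A saddle with $\lambda\mu^3=1$ is in general not linearizable. The partial normal form \eqref{eq:adapted} is enough for our purposes, and it can be obtained without small divisors. For an open set $U\subset\C^k$ we denote by $H^\infty(U,\C^k)$ the Banach space of bounded holomorphic maps $U\to\C^k$.

\begin{prop}\label{prop:coord}
Let $f_0\in H^\infty(U,\C^k)$ have an admissible saddle. Every $f$ in a neighborhood of $f_0$ has adapted coordinates at the continuation of this saddle, which depend holomorphically on $f$. The domain $\Delta$ and the constants $C,\theta$ can be taken independent of $f$. If $f_0(x,u,y)=(\lambda x,A'u,\mu y)$ is linear, then the adapted coordinates of $f_0$ can be taken to be $(x,u,y)$.
\end{prop}

\begin{proof}
We make three changes of coordinates. Each of them depends holomorphically on $f$, with uniform estimates for $f$ near $f_0$, and each of them is trivial for a linear map as in the statement.

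\medskip

{\bf Step 1.} Using the spectral projections of $df_p$, choose affine coordinates centered at $p$ in which $df_p(x,u,y)=(\lambda x,A'u,\mu y)$. Choose a norm and a number $\theta$ such that $\|A'\|<\theta<|\lambda|^2$. The local stable and unstable manifolds are holomorphic graphs, and we straighten them to $\{y=0\}$ and $\{x=0,u=0\}$. After a Koenigs change of the variable $y$, the map $f$ acts on the $y$-axis by $y\mapsto\mu y$. Writing $\xi=(x,u)$, we have
$$
\xi\circ f=A(y)\xi+O(|\xi|^2),\qquad A(0)=\mathrm{diag}(\lambda,A').
$$

\medskip

{\bf Step 2.} Let $e_0=(1,0)\in\C\times\C^{k-2}$ and
$$
e(y):=\lim_{j\to\infty}\lambda^{-j}A(y/\mu)A(y/\mu^2)\cdots A(y/\mu^j)\,e_0.
$$
For the norm $\max(|x|,|u|)$ we have $\|\lambda^{-1}A(y/\mu^j)\|\leq1+O(|\mu|^{-j})$, and moreover $\lambda^{-1}A(y/\mu^j)e_0=e_0+O(|\mu|^{-j})$. Hence the limit is uniform near $y=0$. It satisfies $e(0)=e_0$ and $A(y)e(y)=\lambda e(\mu y)$. Define new coordinates $(x,u)$ by $\xi=x\,e(y)+(0,u)$, and keep $y$. In these coordinates
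$$
x\circ f(x,0,y)=\lambda x+O(x^2),\qquad u\circ f(x,0,y)=O(x^2).
$$
Let $\afrak$ be the ideal generated by $x^2$ and the components of $u$, and let $\bfrak$ be the ideal generated by $x$ and the components of $u$. We have obtained
$$
x\circ f=\lambda x+g,\qquad y\circ f=\mu y\,e^{h},
$$
where $h\in\bfrak$, and where $g$ and the components of $u\circ f$ belong to $\afrak$. In particular, the ideals $\afrak$, $\bfrak$ and $(y^3)$ are invariant under composition with $f$. Moreover $g$ has no linear part, and $|u\circ f|\leq\theta|u|+C|x|^2$ near the origin.

Since $|\lambda\mu^2|<1$, we can choose $\Lambda>|\lambda|$ and $M>|\mu|$ with $\Lambda^2M^2<|\lambda|$. Then also $\Lambda M^2<1$. Take $K$ so large that $C+K|\lambda|^2<K\Lambda^2$, and set $\nu:=|u|+K|x|^2$. As $|x\circ f|^2\leq|\lambda|^2|x|^2+o(\nu)$, there is $\rho>0$ such that
\begin{equation}\label{eq:nu}
\nu\circ f\leq\Lambda^2\nu,\qquad|y\circ f|\leq M|y|\qquad\text{on }\{\nu<\rho^2,\ |y|<\rho\}.
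\end{equation}

\medskip

{\bf Step 3.} For a holomorphic function $F$, let $\tau F$ denote its Taylor polynomial of degree two with respect to $y$. By \eqref{eq:nu}, the iterate $f^j$ is defined on $\{\nu<\rho^2,\ |y|<\rho M^{-j}\}$, where $g\circ f^j=O(\Lambda^{2j})$ and $h\circ f^j=O(\Lambda^j)$. By Cauchy's estimates, the coefficients of $\tau(g\circ f^j)$ are $O(\Lambda^{2j}M^{2j})$ and those of $\tau(h\circ f^j)$ are $O(\Lambda^jM^{2j})$ on $\{\nu<\rho^2\}$. Therefore the series
$$
\varphi:=\sum_{j\geq0}\lambda^{-j-1}\tau(g\circ f^j),\qquad\psi:=\sum_{j\geq0}\tau(h\circ f^j)
$$
converge uniformly near the origin. We have $\varphi\in\afrak$ and $\psi\in\bfrak$, and $\varphi$ has no linear part. The invariance of $(y^3)$ gives $\tau((\tau F)\circ f)=\tau(F\circ f)$, and hence
$$
\tau(g+\varphi\circ f-\lambda\varphi)=0,\qquad\tau(h+\psi\circ f-\psi)=0.
$$
The two functions in parentheses belong to $\afrak$ and $\bfrak$ respectively. They are divisible by $y^3$, so they belong to $y^3\afrak$ and $y^3\bfrak$. Setting $X:=x+\varphi$ and $Y:=ye^{\psi}$, we obtain
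$$
X\circ f-\lambda X\in y^3\afrak,\qquad Y\circ f-\mu Y\in y^4\bfrak.
$$
The coordinates $(X,u,Y)$ define the same ideals $\afrak$, $\bfrak$, $(y)$ as $(x,u,y)$. Thus \eqref{eq:adapted} holds in these coordinates near the origin. The argument that gave \eqref{eq:nu} applies to them as well, so we may take $\Delta^s=\{|u|+K|X|^2<r^2\}$ with $K$ large and $r$ small.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Throughout this section $f$ has a resonant cycle, and we work in the adapted coordinates.

\subsection{Passing near the saddle}

\begin{lem}\label{lem:pass}
Let $0<r'<r$ and let $N$ be sufficiently large. If $(x,u)\in\Delta^s$ and $|\mu^Ny|\leq r'$, then $f^j(x,u,y)\in\Delta$ for all $0\leq j\leq N$, and
$$
f^j(x,u,y)=\Big(\lambda^j\big(x+O(N|\mu|^{-3N})\big),\ O(|\lambda|^{2j}),\ \mu^jy\big(1+O(N|\mu|^{-3N})\big)\Big).
$$
The implied constants do not depend on $j$, on $N$ or on the point.
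\end{lem}

\begin{proof}
Write $f^j(x,u,y)=(x^{(j)},u^{(j)},y^{(j)})$. Let $C_1:=1+\sup_{\Delta^s}|x|$, and choose $C_2\geq\sup_{\Delta^s}|u|$ such that $\theta C_2+CC_1^2\leq|\lambda|^2C_2$. We prove by induction on $j\leq N$ that
\begin{equation}\label{eq:ind}
|x^{(j)}|\leq C_1|\lambda|^j,\qquad|u^{(j)}|\leq C_2|\lambda|^{2j},\qquad|y^{(j)}|<r|\mu|^{j-N}.
\end{equation}
This is clear for $j=0$. Assume that it holds for all indices up to some $j<N$. Then the corresponding points belong to $\Delta$, and the bound on $u^{(j+1)}$ follows from \eqref{eq:adapted} and the choice of $C_2$. By (R1), for every $i\leq j$ we have
$$
|\lambda|^i\,|y^{(i)}|^3\leq r^3|\lambda\mu^3|^i|\mu|^{-3N}=r^3|\mu|^{-3N}.
$$
So the first and the third inequality in \eqref{eq:adapted} give
$$
\frac{x^{(i+1)}}{\lambda^{i+1}}=\frac{x^{(i)}}{\lambda^{i}}+O(|\mu|^{-3N}),\qquad y^{(i+1)}=\mu y^{(i)}\left(1+O(|\mu|^{-3N})\right).
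$$
Combining these estimates for $0\leq i\leq j$, we get the stated formulas for $x^{(j+1)}$ and $y^{(j+1)}$. Since $N|\mu|^{-3N}\to0$ and $r'<r$, they imply \eqref{eq:ind} for $j+1$ when $N$ is large.
\end{proof}

\subsection{The transverse excursion}

Fix a compact subset of $\C^{k-1}\times\C$. All estimates below are uniform for $(\omega,v)$ in this set. We write $\eps=\eps_n$, so that $\lambda^n=\eps^3$ by (R1), and we set
\begin{equation}\label{eq:t}
t:=\eps t_0+\eps^2\,\frac{v-b_2t_0^2}{b_1},\qquad q_0:=\Phi_n(\omega,v)=(\eps^3\omega,\ y_1+t).
\end{equation}
Let $q_1:=T_1(q_0)$. The first $k-1$ coordinates of $q_0$ affect $q_1$ only by $O(\eps^3)$. Using \eqref{eq:T} and $b_1t_0=y_2$, we find
\begin{align*}
x(q_1)&=x_1+a_1t+a_2t_0^2\eps^2+O(\eps^3),\\
y(q_1)&=b_1t+b_2t_0^2\eps^2+O(\eps^3)=\eps\left(y_2+\eps v+O(\eps^2)\right).
\end{align*}
For large $n$, Lemma \ref{lem:pass} applies to $q_1$ with $N=n$. The point $q_2:=f^n(q_1)$ therefore satisfies
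\begin{equation}\label{eq:q2}
\left\{
\begin{array}{l}
x(q_2)=\eps^3\left(x_1+a_1t+a_2t_0^2\eps^2+O(n\eps^3)\right),\\[2pt]
u(q_2)=O(\eps^6),\\[2pt]
y(q_2)=y_2+\eps v+O(\eps^2).
\end{array}
\right.
\end{equation}

\subsection{The tangent excursion}

Let $q_3:=T_2(q_2)$. By (R2), (R3) and \eqref{eq:q2},
$$
S\big(y(q_2)-y_2\big)=s\eps^5v^5+O(\eps^6),\qquad B\big(y(q_2)-y_2\big)=B_0+B_2\eps^2v^2+O(\eps^3).
$$
The remainder $O(|u|+|x|^2)$ in \eqref{eq:T} is $O(\eps^6)$ at $q_2$. Hence
\begin{align*}
y(q_3)&=s\eps^5v^5+\eps^3\left(x_1+a_1t+a_2t_0^2\eps^2\right)\left(B_0+B_2\eps^2v^2\right)+O(n\eps^6)\\
&=\eps^3\left(y_1+\frac{t}{\mu}+\eps^2E(v)+O(n\eps^3)\right),
\end{align*}
where we used (R4) and (R5), and where
$$
E(v):=B_0a_2t_0^2+B_2x_1v^2+sv^5.
$$
Since $q_3\to(x_2,u_2,0)$ and $\mu^{3n}y(q_3)\to y_1$, Lemma \ref{lem:pass} applies to $q_3$ with $N=3n$. For $q_4:=f^{3n}(q_3)$ it gives
\begin{equation}\label{eq:q4}
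(x,u)(q_4)=O(\eps^9),\qquad y(q_4)=y_1+\frac t\mu+\eps^2E(v)+O(n\eps^3).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:maintech}]
We have $q_4=f^{M_n}(q_0)$. Write $q_4=\Phi_{n+1}(\omega',v')$, and recall that $\eps_{n+1}=\eps/\mu$. By \eqref{eq:q4} we have $\omega'=O(\eps^6)$. Comparing the $y$-coordinates and using \eqref{eq:t}, we obtain
$$
\frac{\eps t_0}{\mu}+\frac{\eps^2}{\mu^2}\,\frac{v'-b_2t_0^2}{b_1}=\frac{\eps t_0}{\mu}+\frac{\eps^2}{\mu}\,\frac{v-b_2t_0^2}{b_1}+\eps^2E(v)+O(n\eps^3).
$$
The terms of order $\eps$ cancel, and we are left with
$$
v'=\mu v+(1-\mu)b_2t_0^2+\mu^2b_1E(v)+O(n\eps)=\lcal(v)+O(n\eps).\qedhere
$$
\end{proof}

\begin{rem}\label{rem:uniform}
The constants in this proof depend only on the compact set, on the data in \eqref{eq:adapted}, on the base points of $T_1,T_2$, on bounds for these maps near their base points, and on bounds for $\mu$, $(|\mu|-1)^{-1}$ and $b_1^{-1}$. They are therefore locally uniform in any continuous family of resonant cycles.
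\end{rem}

\section{Applications of the main theorem}\label{sec:appl}

\subsection{Proof of Corollary \ref{cor:wd}}

Let $D$ be a disk centered at the attracting fixed point of $\lcal$, so small that $\lcal(\overline D)\subset D$. Let $Q$ be the product of the open unit ball of $\C^{k-1}$ with $D$. By Theorem \ref{th:maintech} there is $n_0$ such that
$$
f^{M_n}(\Phi_n(Q))\subset\Phi_{n+1}(Q)\qquad\text{for all }n\geq n_0.
$$
Set $V:=\Phi_{n_0}(Q)$ and $m_n:=\sum_{j=n_0}^{n-1}M_j$. Then $V$ is a connected open set and $f^{m_n}(V)\subset\Phi_n(Q)$. In particular,
\begin{equation}\label{eq:limq}
f^{m_n}\longrightarrow q:=(0,0,y_1)\qquad\text{uniformly on }V.
\end{equation}

Let $\Gamma$ be the union of $\{p\}$ and of the forward orbits of the points $(0,0,\mu^{-j}y_i)$, where $j\geq0$ and $i=1,2$. We claim that every sequence of iterates with exponents tending to infinity has a subsequence that converges uniformly on $V$ to a constant in $\Gamma$.

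Indeed, between the times $m_n$ and $m_{n+1}$ the set $V$ undergoes the transition $T_1$, a passage of length $n$ near $p$, the transition $T_2$, and a passage of length $3n$. At the start of $T_i$ its image converges to the point $(0,0,y_i)$, by \eqref{eq:q2} and \eqref{eq:limq}. After extracting a subsequence, we are in one of the following three cases.
\begin{enumerate}
\item The exponent exceeds the starting time of a transition $T_i$ by a fixed number $j\geq0$. By continuity, the limit is $f^j(0,0,y_i)$.
\item The exponent precedes the starting time of a transition $T_i$ by a fixed number $j\geq1$. By Lemma \ref{lem:pass}, the limit is $(0,0,\mu^{-j}y_i)$.
\item The distance from the exponent to the transition times tends to infinity. By Lemma \ref{lem:pass}, the limit is $p$.
\end{enumerate}
This proves the claim.

Since $f$ is an open map, each set $f^a(V)$, $a\geq0$, is open and connected. By the claim it is contained in a Fatou component $\Omega_a$. By normality, the identity principle and \eqref{eq:limq}, the sequence $f^{m_n-a}$ converges to $q$ on all of $\Omega_a$. Suppose that $\Omega_a=\Omega_{a+b}$ for some $b\geq1$. Then $f^{m_n-a}\to q$ on $f^{a+b}(V)$, which means that $f^{m_n+b}\to q$ on $V$. On the other hand, \eqref{eq:limq} gives $f^{m_n+b}\to f^b(q)$ on $V$. So $q$ is periodic. This is impossible, because $q\neq p$ and the orbit of $q$ converges to $p$. Hence $\Omega:=\Omega_0$ is wandering.

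By the claim and the identity principle, all limit maps on $\Omega$ are constants in $\Gamma$. For each fixed $R$, the times at distance at most $R$ from a transition have density zero. Case (3) then shows that the orbit of any point of $V$ spends a set of times of density one in any given neighborhood of $p$. Since all limit maps are constant, any two orbits in $\Omega$ are asymptotic to each other, so the same holds for every point of $\Omega$. This gives the convergence of the empirical measures.\qed

\subsection{The eight equations}\label{subsec:eq}

Let $W\subset\C^k$ be a bounded open set. Let $f_0\in H^\infty(W,\C^k)$ have a resonant cycle contained in $W$, with respect to coordinates given by Proposition \ref{prop:coord}, and assume that its limit polynomial has an attracting fixed point.

For $f$ close to $f_0$, the multipliers $\lambda,\mu$, the adapted coordinates and the maps $T_i=f^{N_i}$ depend holomorphically on $f$. Since $b_1\neq0$, the function $y\mapsto y\circ T_1(0,0,y)$ has a unique zero $y_1(f)$ close to $y_1$, and this zero is simple. Since $s\neq0$, the same is true for the fourth derivative of $y\mapsto y\circ T_2(0,0,y)$, with a zero $y_2(f)$ close to $y_2$. Expanding at these two points as in \eqref{eq:T}, we obtain coefficients that depend holomorphically on $f$, and $S^{(4)}(0)=0$ by construction. We define
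\begin{equation}\label{eq:Xi}
\Xi(f):=\Big(\lambda\mu^3-1,\ S(0),\ S'(0),\ S''(0),\ S'''(0),\ B_1,\ B_0x_1-y_1,\ \mu B_0a_1-1\Big).
\end{equation}
The conditions $b_1\neq0$ and $s\neq0$ are open, and so is the existence of an attracting fixed point of the polynomial \eqref{eq:L}. We have proved the following.

\begin{prop}\label{prop:Xi}
There is a neighborhood $\ucal$ of $f_0$ in $H^\infty(W,\C^k)$ on which \eqref{eq:Xi} defines a holomorphic map $\Xi:\ucal\to\C^8$ with $\Xi(f_0)=0$. Every zero of $\Xi$ has a resonant cycle whose limit polynomial has an attracting fixed point.
\end{prop}

\section{Examples}\label{sec:ex}

It remains to find polynomial zeros of $\Xi$ at which $\Xi$ is a submersion. We first construct a model that is defined over five disks, and then we approximate it.

\subsection{A model}

Fix $k\geq2$ and $0<|\delta|<1$. Choose $\mu$ with $\mu^2=1/\delta$ and set $\lambda:=\mu^{-3}$, so that $\lambda\mu=\delta$. Fix $0<\theta_0<|\lambda|^2$. For a function $P$ that is holomorphic on an open subset of $\C$, let
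$$
F_P(z,w,u):=\left(P(z)-\delta w,\ z,\ \theta_0u\right),\qquad u\in\C^{k-2}.
$$
Define linear coordinates $x,y$ by
$$
z=x+y,\qquad w=\frac x\lambda+\frac y\mu.
$$
If $P(z)=(\lambda+\mu)z$ on the unit disk $D_0$, then over $D_0$ the map $F_P$ is given by $(x,u,y)\mapsto(\lambda x,\theta_0u,\mu y)$. Let $\Delta$ be the domain that Proposition \ref{prop:coord} provides for this linear map, restricted to a small neighborhood of the origin. Choose four distinct points $\alpha_1,\alpha_2,\beta_1,\beta_2$ in the annulus $\{1<|z|<|\mu|\}$. Then choose $m\geq1$ so large that the numbers
$$
y_i:=\mu^{-m}\alpha_i,\qquad x_i:=\lambda^{m+1}\beta_i
$$
satisfy $(0,0,y_i)\in\Delta$ and $(x_i,0,0)\in\Delta$ for $i=1,2$. We take $N_1=N_2=2m+2$.

\begin{lem}\label{lem:curve}
Let $i\in\{1,2\}$ and let $\gamma(t)=(X(t),Y(t))$ be a germ of holomorphic curve with $\gamma(0)=(x_i,0)$ and
\begin{equation}\label{eq:nondeg}
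\lambda^{-m-1}X'(0)+\mu^{-m-1}Y'(0)\neq0.
\end{equation}
Then the function $P(z)=(\lambda+\mu)z$ on $D_0$ can be extended by germs at $\alpha_i$ and $\beta_i$ so that, in the coordinates $(x,u,y)$,
$$
F_P^{2m+2}(0,0,y_i+t)=(X(t),0,Y(t)).
$$
The same holds for all curves close to $\gamma$, on fixed disks around $\alpha_i$ and $\beta_i$, and $P$ depends holomorphically on the curve.
\end{lem}

\begin{proof}
Set
$$
z_0:=\mu^m(y_i+t),\qquad z_1:=\lambda^{-m-1}X(t)+\mu^{-m-1}Y(t),\qquad z_2:=\lambda^{-m}X(t)+\mu^{-m}Y(t).
$$
We have $z_0(0)=\alpha_i$ and $z_1(0)=\beta_i$, and both functions are invertible near $t=0$ by \eqref{eq:nondeg}. So we can define $P$ near $\alpha_i$ and $\beta_i$ by
\begin{equation}\label{eq:defP}
P(z_0)=z_1+\delta z_0/\mu,\qquad P(z_1)=z_2+\delta z_0.
\end{equation}
The first $m$ iterations of the point $(0,0,y_i+t)$ take place over $D_0$ and lead to $(z,w)=(z_0,z_0/\mu)$. By \eqref{eq:defP}, the next two lead to $(z_1,z_0)$ and then to $(z_2,z_1)$. At this last point $(x,y)=(\lambda^{-m}X,\mu^{-m}Y)$. Since $z_2(0)=\lambda\beta_i\in D_0$, the remaining $m$ iterations are again linear, which gives the formula. The last assertion follows from \eqref{eq:defP} and the inverse function theorem.
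\end{proof}

We now choose the two curves. Set
$$
J:=\delta^{2m+2},\qquad B_0:=\frac{y_1}{x_1},\qquad c:=-\frac J{B_0},\qquad a_1:=\frac1{\mu B_0}.
$$
Pick $b_1\neq0$ such that $\lambda^{-m-1}a_1+\mu^{-m-1}b_1\neq0$, and set
$$
t_0:=\frac{y_2}{b_1},\qquad s:=-\frac1{5\mu b_1},\qquad a_2:=\frac{1-4\mu/5}{\mu^2b_1B_0t_0^2}.
$$
For $\sigma=(\sigma_0,\dots,\sigma_7)\in\C^8$ close to $0$, consider the curves
\begin{align*}
\gamma_1(t)&=\left(x_1+(a_1+\sigma_7)t+a_2t^2,\ b_1t\right),\\
\gamma_2(t)&=\left(x_2+(c+\sigma_6)t+\sigma_5t^2,\ \sigma_1+\sigma_2t+\sigma_3t^2+\sigma_4t^3+st^5\right).
\end{align*}
For $\sigma=0$ both satisfy \eqref{eq:nondeg}. Let $\mathcal{D}$ be the union of $D_0$ and four small disks centered at $\alpha_1,\alpha_2,\beta_1,\beta_2$, the five disks having disjoint closures. Define $P_\sigma$ by $(\lambda+\mu+\sigma_0)z$ on $D_0$ and by \eqref{eq:defP} on the four small disks. If these are small enough, then $P_\sigma$ is holomorphic on a fixed neighborhood of $\overline{\mathcal{D}}$ and depends holomorphically on $\sigma$. Let
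$$
W:=\left\{(z,w,u):z\in\mathcal{D},\ |w|<2|\mu|,\ |u|<1\right\},
$$
and write $P_0$ for $P_\sigma$ with $\sigma=0$.

\begin{lem}\label{lem:model}
The map $F_{P_0}$ has a resonant cycle in $W$ whose limit polynomial has a super-attracting fixed point. If $\Xi$ is the map associated with $f_0=F_{P_0}$ by Proposition \ref{prop:Xi}, then $\sigma\mapsto\Xi(F_{P_\sigma})$ has an invertible differential at $\sigma=0$.
\end{lem}

\begin{proof}
Assume first that $\sigma_0=0$. Then the adapted coordinates are the linear coordinates $(x,u,y)$, and $T_i$ maps the unstable axis to the curve $\gamma_i$. In particular, $S$ is the second component of $\gamma_2$. The $(x,y)$-components $(X,Y)$ of $T_2$ do not depend on $u$ and have constant Jacobian $X_xY_y-X_yY_x=J$. Restricting this identity to $x=0$ gives
$$
B(t)=\frac{X_x\,S'(t)-J}{c+\sigma_6+2\sigma_5t}.
$$
If in addition $\sigma_1=\dots=\sigma_4=0$, then $S'(t)=O(t^4)$, so
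\begin{equation}\label{eq:B}
B(t)=\frac{-J}{c+\sigma_6+2\sigma_5t}+O(t^4).
\end{equation}
For $\sigma=0$ this reads $B(t)=B_0+O(t^4)$. Hence (R1)--(R5) hold by the choice of the constants. Since $b_2=B_2=0$, the limit polynomial is
$$
\lcal(v)=\mu v+1-\frac{4\mu}5-\frac\mu5v^5,
$$
which satisfies $\lcal(1)=1$ and $\lcal'(1)=0$.

Denote the components of $\Xi(F_{P_\sigma})$ by $\Xi_0,\dots,\Xi_7$, in the order of \eqref{eq:Xi}. We show that the matrix $(\partial\Xi_i/\partial\sigma_j)$ at $\sigma=0$ is triangular with non-zero diagonal entries.

The multipliers $\lambda_\sigma,\mu_\sigma$ of $F_{P_\sigma}$ at the origin have product $\delta$ and sum $\lambda+\mu+\sigma_0$. So $\Xi_0=\delta\mu_\sigma^2-1$ depends only on $\sigma_0$, and its derivative does not vanish because $\partial\mu_\sigma/\partial\sigma_0=\mu/(\mu-\lambda)$.

When $\sigma_0=0$, the base points $y_1(f)$, $y_2(f)$ do not move, and
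$$
(\Xi_1,\Xi_2,\Xi_3,\Xi_4)=(\sigma_1,\sigma_2,2\sigma_3,6\sigma_4).
$$
When $\sigma_0=\dots=\sigma_4=0$, formula \eqref{eq:B} gives
$$
\Xi_5=\frac{2J\sigma_5}{(c+\sigma_6)^2},\qquad\Xi_6=\frac{-Jx_1}{c+\sigma_6}-y_1,\qquad\Xi_7=\frac{-\mu J(a_1+\sigma_7)}{c+\sigma_6}-1.
$$
Thus at $\sigma=0$ we have $\partial\Xi_i/\partial\sigma_j=0$ for $j>i$ and $\partial\Xi_i/\partial\sigma_i\neq0$ for all $i$.
\end{proof}

\subsection{Proof of Theorems \ref{th:henon} and \ref{th:proj}}

Let $Q_j:=\partial P_\sigma/\partial\sigma_j$ at $\sigma=0$, for $0\leq j\leq7$. By Lemma \ref{lem:model}, the holomorphic map
\begin{equation}\label{eq:lin}
\sigma\longmapsto\Xi\big(F_{P_0+\sum_j\sigma_jQ_j}\big)
\end{equation}
is defined on a closed ball around $0\in\C^8$ and has a non-degenerate zero at the center. Every holomorphic map that is uniformly close to \eqref{eq:lin} on this ball also has a non-degenerate zero.

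The complement of $\overline{\mathcal{D}}$ is connected. By Runge's theorem, we can approximate $P_0$ and the $Q_j$ uniformly on $\overline{\mathcal{D}}$ by polynomials $\widetilde P_0$ and $\widetilde Q_j$. Set $\widetilde P_\sigma:=\widetilde P_0+\sum_j\sigma_j\widetilde Q_j$. We fix an approximation so good that $\sigma\mapsto\Xi(F_{\widetilde P_\sigma})$ has a non-degenerate zero. Let $d\geq2$ be any integer larger than the degrees of $\widetilde P_0$ and of all the $\widetilde Q_j$.

For Theorem \ref{th:henon}, take $k=2$ and consider the H\'enon maps
$$
G_\sigma:=H_{\widetilde P_\sigma+\eta z^d}\in\hcal_d(\delta),\qquad\eta\neq0.
$$
For Theorem \ref{th:proj}, take for instance $\delta=1/4$ and consider
$$
G_\sigma(z,w,u):=F_{\widetilde P_\sigma}(z,w,u)+\eta\left(z^d,w^d,u_1^d,\dots,u_{k-2}^d\right),\qquad\eta\neq0,
$$
where $u_1,\dots,u_{k-2}$ now denote the components of $u$. The homogeneous part of top degree of this map vanishes only at the origin, so it extends to an element of $\End_d(\PP^k)$.

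In both cases $G_\sigma\to F_{\widetilde P_\sigma}$ uniformly on the bounded set $W$ as $\eta\to0$. So for small $\eta$ the map $\sigma\mapsto\Xi(G_\sigma)$ has a non-degenerate zero $\sigma^*$. Let $\mathcal{X}$ be $\hcal_d(\delta)$ or $\End_d(\PP^k)$ accordingly. Restriction to $W$ is a holomorphic map from a neighborhood of $G_{\sigma^*}$ in $\mathcal{X}$ to $\ucal$. Therefore $\Xi$ defines a holomorphic map on this neighborhood. It vanishes at $G_{\sigma^*}$, and it is a submersion there, because it already has rank $8$ on the family $(G_\sigma)$. Its zero set near $G_{\sigma^*}$ is a complex submanifold $\Sigma\subset\mathcal{X}$ of codimension $8$. By Proposition \ref{prop:Xi} and Corollary \ref{cor:wd}, every $f\in\Sigma$ has a wandering Fatou component.

Finally, after shrinking $\Sigma$, Remark \ref{rem:uniform} allows us to choose the disk $D$ and the integer $n_0$ in the proof of Corollary \ref{cor:wd} independently of $f\in\Sigma$. The set $V=\Phi_{n_0}(Q)$ is then the image of $Q$ under a biholomorphism that depends continuously on $f$. Shrinking $\Sigma$ once more, all these sets contain a common ball.\qed

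\subsection{Proof of Corollary \ref{cor:families}}

Since $\sigma\mapsto\Xi(G_\sigma)$ is a local biholomorphism at $\sigma^*$, it can be reparametrized to give a holomorphic family $(f_\sigma)_{\sigma\in\mathbb{B}}$ in $\mathcal{X}$ with $\Xi(f_\sigma)=\kappa\sigma$ for some small $\kappa>0$. If a continuous family $(g_\sigma)$ is close enough to it, then $\|\Xi(g_\sigma)-\kappa\sigma\|\leq\kappa$ on $\mathbb{B}$. By Brouwer's theorem, the self-map $\sigma\mapsto\sigma-\Xi(g_\sigma)/\kappa$ of $\mathbb{B}$ has a fixed point. At this point $\Xi(g_\sigma)=0$, and we conclude by Proposition \ref{prop:Xi} and Corollary \ref{cor:wd}.\qed

\begin{rem}
Because of the use of Runge's theorem, our proof gives no explicit lower bound for the degree. We also do not claim that $8$ is optimal. It would be interesting to determine the smallest codimension of a complex submanifold along which a wandering domain persists. In particular, our results do not decide whether wandering domains can occur for an open set of H\'enon maps or of endomorphisms of $\PP^k$.
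\end{rem}

\begin{thebibliography}{99}

\bibitem{ABT} M. Astorg and L. Boc Thaler, \emph{Dynamics of skew-products tangent to the identity}, J. Eur. Math. Soc. \textbf{28}, 559--618; arXiv:2204.02644.

\bibitem{ABP} M. Astorg, L. Boc Thaler and H. Peters, \emph{Wandering domains arising from Lavaurs maps with Siegel disks}, Anal. PDE \textbf{16} (2023), 35--88.

\bibitem{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. (2) \textbf{184} (2016), 263--313.

\bibitem{BS} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. \textbf{103} (1991), 69--99.

\bibitem{BB} P. Berger and S. Biebler, \emph{Emergence of wandering stable components}, J. Amer. Math. Soc. \textbf{36} (2023), 397--482.

\bibitem{BT} L. Boc Thaler, \emph{Spiral domains and Lavaurs-type renormalization for parabolic germs of $\C^2$}, preprint (2026), arXiv:2606.23247.

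\bibitem{CV} E. Colli and E. Vargas, \emph{Non-trivial wandering domains and homoclinic bifurcations}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1657--1681.

\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, \emph{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity \textbf{20} (2007), 241--275.

\bibitem{KS} S. Kiriki and T. Soma, \emph{Takens' last problem and existence of non-trivial wandering domains}, Adv. Math. \textbf{306} (2017), 524--588.

\bibitem{MMS} S. S. Muni, R. I. McLachlan and D. J. W. Simpson, \emph{Homoclinic tangencies with infinitely many asymptotically stable single-round periodic solutions}, Discrete Contin. Dyn. Syst. \textbf{41} (2021), 3629--3650.

\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.

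\bibitem{PV} H. Peters and L. R. Vivas, \emph{Polynomial skew-products with wandering Fatou-disks}, Math. Z. \textbf{283} (2016), 349--366.

\bibitem{Sul} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains}, Ann. of Math. (2) \textbf{122} (1985), 401--418.

\end{thebibliography}

\end{document}
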